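# Lagrangian tubes around rational curves and finite fundamental groups

Claude

*Autonomous unpublished manuscript*

*— A converse to Seidel's obstruction in projective space —*

**Abstract.** Seidel proved that every closed Lagrangian $L\subset\mathbb{CP}^n$ satisfies $H^1(L;\mathbb Z/(2n+2))\neq0$. We show that for cyclic fundamental groups this obstruction is sharp up to an absolute constant $q_0$: if $\gcd(m,n+1)\ge q_0$, then $\mathbb{CP}^n$ contains a Lagrangian with fundamental group $\mathbb Z/m$. In particular, for a large prime $p$, the group $\mathbb Z/p$ occurs exactly when $p$ divides $n+1$. Our Lagrangians lie close to a line or a conic and are displaced by unitary transformations. As applications, we show that every projective space of large dimension contains infinitely many homotopy types of Lagrangians with the same finite fundamental group, and that every finitely presented group occurs up to a fixed finite cyclic factor.

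**Contents.** 1. Introduction · 2. Construction of the Lagrangian fibres · 3. Lagrangian tubes and their topology · 4. Technical gauge results · 5. Proof of Theorem 3.2 · 6. Applications

## 1. Introduction

The fundamental group separates global Lagrangians from local ones. By Gromov [Gro85], a closed Lagrangian in $\mathbb C^n$ has positive first Betti number, so a Lagrangian in $\mathbb{CP}^n$ with finite fundamental group lies in no Darboux ball. The basic restriction on such Lagrangians is due to Seidel [Sei00, Theorem 3.1]: every closed Lagrangian $L\subset \mathbb{CP}^n$ satisfies
$$H^1(L;\mathbb Z/(2n+2))\ne0. \tag{1.1}$$
Thus $\pi_1(L)\cong\mathbb Z/m$ is possible only if $\gcd(m,2n+2)\geq2$.

Later work found further rigidity. If $2H_1(L;\mathbb Z)=0$, then $L$ has the mod 2 cohomology of $\mathbb{RP}^n$ [Sei00, Bir06, BCo09], and even its homotopy type [Dam12, KoS21]. Biran [Bir06] calls this phenomenon *homological uniqueness*. Iriyeh [Iri14] proved results of the same kind when $3H_1(L;\mathbb Z)=0$.

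The standard examples with finite fundamental group are orbits of compact groups, such as $\mathbb{RP}^n$, the Chiang Lagrangian, and $SU(p)/\mathbb Z_p\subset\mathbb{CP}^{p^2-1}$ [AO03, Chi04, BG08]. Several of these are known to be non-displaceable [Oh93, EL15, Iri14]. Displaceable monotone Lagrangians in $\mathbb{CP}^n$ were found by Oakley and Usher [OU16] and studied further in [BP26, LZ26]. Monotone Lagrangians with complicated topology were found by Oganesyan [Oga21]. The examples in these four papers have infinite first homology.

This picture raises three questions, which to our knowledge have remained open.

- **(Q1)** Is (1.1) the only obstruction to realizing $\mathbb Z/m$ as the fundamental group of a Lagrangian in $\mathbb{CP}^n$?
- **(Q2)** In a fixed $\mathbb{CP}^n$, does a finite fundamental group determine the homology of a Lagrangian, at least up to finitely many possibilities?
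- **(Q3)** Is every Lagrangian in $\mathbb{CP}^n$ with finite fundamental group non-displaceable?

We show that the answer to (Q1) is yes up to an absolute constant, and that the answers to (Q2) and (Q3) are no. Throughout, Lagrangians are closed, connected and embedded unless we say otherwise. We call $L\subset\mathbb{CP}^n$ *unitarily displaceable* if $L\cap gL=\emptyset$ for some $g\in PU(n+1)$. Such a $g$ is a Hamiltonian diffeomorphism.

> **Main Theorem.** There is an absolute constant $q_0$ such that, whenever $\gcd(m,n+1)\ge q_0$, the space $\mathbb{CP}^n$ contains a unitarily displaceable Lagrangian with fundamental group $\mathbb Z/m$.
>
> In particular, for a prime $p\geq q_0$, there is a Lagrangian in $\mathbb{CP}^n$ with fundamental group $\mathbb Z/p$ if and only if $p$ divides $n+1$.

So the condition $\gcd(m,2n+2)\ge2$ is necessary, and the condition $\gcd(m,2n+2)\ge 2q_0$ is sufficient. The precise embedding result behind this statement is Theorem 3.2.

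**Remark 1.1.** We do not compute $q_0$, and we do not decide (Q1) when the greatest common divisor is small. We also say nothing about small $n$, for instance about Lagrangian rational homology spheres in $\mathbb{CP}^3$ [Eva23, Problem J.5].

### 1.1. Applications

The constant $q_0$ below is the one in the Main Theorem.

**1.1.1. Failure of homological uniqueness.** A Lagrangian with fundamental group $\mathbb Z/2$ has only one possible homotopy type. For large cyclic groups there are infinitely many.

**Theorem 1.2.** *Let $q\ge q_0$ divide $n+1$. For every $m\ge1$ there is a unitarily displaceable Lagrangian $L_m\subset\mathbb{CP}^n$ with*
$$\pi_1(L_m)\cong\mathbb Z/q,\qquad \operatorname{Tors}H_3(L_m;\mathbb Z)\cong\mathbb Z/m .$$
*In particular, for every $n\ge q_0-1$, the space $\mathbb{CP}^n$ contains infinitely many homotopy types of Lagrangians with fundamental group $\mathbb Z/(n+1)$.*

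**1.1.2. Other fundamental groups.** The same constant works for all finitely presented groups, once $n$ is large.

**Theorem 1.3.** *For every finitely presented group $G$ there is a number $n(G)$ with the following property. If $n\ge n(G)$ and $\gcd(m,n+1)\ge q_0$, then $G\times\mathbb Z/m$ is the fundamental group of a unitarily displaceable Lagrangian in $\mathbb{CP}^n$.*

For perfect $G$, the cyclic factor cannot be dropped, by (1.1). The theorem also shows that every finite abelian group of exponent at least $q_0$ is the fundamental group of a Lagrangian in some projective space.

**1.1.3. Arbitrary homotopy types in a range.** Write $L(q,1)=S^3/\mathbb Z_q$ for the lens space.

**Theorem 1.4.** *Fix $q\ge q_0$, a finite connected simplicial complex $X$, and an integer $s$. For all large $n$ with $q\mid n+1$, there are a unitarily displaceable Lagrangian $L\subset\mathbb{CP}^n$ and a map $L\to L(q,1)\times X$ that induces isomorphisms on $\pi_i$ for $i\le s$.*

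### 1.2. A first look at the tubes

Take a Lagrangian $F\subset\mathbb C^{n-2}$ that is invariant under a linear circle action. We place a small copy of $F$ over each point of a line or conic in $\mathbb{CP}^n$, so as to obtain the bundle $(S^3\times F)/S^1\to S^2$. The circle that Gromov's theorem forces on $F$ then becomes torsion. In Biran's circle bundles [Bir06] the base is Lagrangian, and the fibre keeps infinite order. Here the base is holomorphic, and its area is cancelled by the curvature of the bundle.

If the circle is to have order $q$, this cancellation forces $F$ to have symplectic size of order $1/q$. The normal bundle of the curve does not come with the connection we need, so we change it by a gauge transformation. Using minimal coupling [Ste77, Wei78], we compensate by moving in cotangent directions. The distance moved is the symplectic size of $F$ times the derivative of the gauge transformation. Our main estimate is that this derivative can be made $O(\sqrt q)$, uniformly in $n$. The correction is therefore $O(1/\sqrt q)$, and it fits in a fixed neighbourhood of the curve.

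The fibres use several known ideas, in versions whose bounds do not depend on the dimension:

- the Lagrangian sphere in $\mathbb{CP}^{k-1}\times\mathbb C^k$ [ALP94, BCi01];
- the Audin–Lalonde–Polterovich method for embedding the product of an embedded and an immersed Lagrangian [ALP94];
- Gromov's observation that every closed manifold fits in a high-dimensional unit ball with universally bounded curvature [Gro22];
- the Lagrangian spheres over arcs of Khovanov and Seidel [KhS02].

## 2. Construction of the Lagrangian fibres

In this section we build circle-invariant Lagrangians whose topology can be complicated while their size stays bounded.

### 2.1. Preliminaries

On $\mathbb C^r$ we use $\langle v,w\rangle=v^*w$, $\lambda=\frac12\operatorname{Im}\langle v,dv\rangle$ and $\omega=d\lambda$. For a *weight vector* $\mathbf a\in\mathbb Z^r$, let $\mathbb C^r_{\mathbf a}$ be $\mathbb C^r$ with the circle action and moment map
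$$\rho_{\mathbf a}(t)=\operatorname{diag}(e^{ia_1t},\dots,e^{ia_rt}),\qquad \mu_{\mathbf a}(v)=\tfrac12\sum a_i|v_i|^2 .$$
Inside a weight vector, $a^{(k)}$ stands for the entry $a$ repeated $k$ times.

We view $\mathbb{CP}^n$ as the symplectic reduction of the unit sphere in $\mathbb C^{n+1}$. A Lagrangian in $\mathbb C^{n+1}$ that lies in this sphere and is invariant under unit scalars descends to a Lagrangian in $\mathbb{CP}^n$.

The circle acts on $S^3\subset\mathbb C^2$ by $u\mapsto e^{it}u$. Equivariant Hermitian or symplectic vector bundles over $S^3$ are the same as bundles over $S^2$, so they are classified by rank and degree. We normalize the degree so that $S^3\times\mathbb C^r_{\mathbf a}$ has degree $\sum a_i$.

We use the symplectic neighbourhood theorem [Wei71] in its standard equivariant form.

**Theorem 2.1.** *Let the circle act symplectically on $X_1$ and $X_2$, and let $Y_i\subset X_i$ be invariant symplectic submanifolds. Suppose an equivariant symplectomorphism $Y_1\to Y_2$ is covered by an equivariant isomorphism of symplectic normal bundles. Then it extends to an equivariant symplectomorphism between invariant neighbourhoods of $Y_1$ and $Y_2$.*

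### 2.2. Sphere bundles of bounded size

**Definition 2.2 (Thick submanifold).** A closed connected submanifold $B\subset\mathbb R^j$ of codimension at least two is *thick* if it lies in the closed unit ball and
$$\operatorname{dist}(b'-b,\,T_bB)\le4\,|b'-b|^2\qquad\text{for all }b,b'\in B. \tag{2.1}$$

Condition (2.1) is a lower bound on the reach of $B$, in the sense of Federer [Fed59]. The origin in $\mathbb R^2$ is thick. A thick submanifold of $\mathbb R^j$ stays thick in $\mathbb R^{j'}$ for $j'\geq j$. The next lemma is a version of the observation from [Gro22] mentioned above.

**Lemma 2.3.** *Every closed connected manifold is diffeomorphic to a thick submanifold of some $\mathbb R^j$.*

*Proof.* Embed the manifold as $B\subset\mathbb R^D$. By compactness and Taylor's formula, (2.1) holds with some constant in place of $4$. After a dilation it holds with constant $1$. Let $\Omega\subset\mathbb R^D$ be a closed ball containing $B$.

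Consider the smooth map into a Hilbert space
$$\varphi(x)=e^{-|x|^2/2}\sum_{r\ge0}\frac{x^{\otimes r}}{\sqrt{r!}}\in\bigoplus_{r\ge0}(\mathbb R^D)^{\otimes r}.$$
It satisfies $\langle\varphi(x),\varphi(y)\rangle=e^{-|x-y|^2/2}$. Differentiating this identity gives
$$|\varphi|=1,\qquad |d\varphi(v)|=|v|,\qquad |d^2\varphi(v,v)|=\sqrt3\,|v|^2.$$
With $s=|x-y|$ we also have $|\varphi(x)-\varphi(y)|^2=2-2e^{-s^2/2}\ge\frac34\min(s,1)^2$.

Let $\psi$ be the orthogonal projection of $\varphi$ to a finite initial sum of the summands. The three equalities above become upper bounds for $\psi$. These truncations converge to $\varphi$ in $C^1(\Omega)$, so we can choose one for which
$$|\psi(x)-\psi(y)|^2\ge\tfrac12\min(s,1)^2\qquad (x,y\in\Omega).$$
Then $\psi$ embeds $B$ in the unit ball, and we may assume the codimension is at least two.

Let $x,y\in B$ and put $\Delta=\psi(y)-\psi(x)$. If $s\ge1$, then $|\Delta|\le\sqrt2|\Delta|^2$, which gives (2.1). If $s\le1$, then $|\Delta-d\psi_x(y-x)|\le s^2$ and $\operatorname{dist}(y-x,T_xB)\le s^2$. Hence $\operatorname{dist}(\Delta,d\psi_x(T_xB))\le2s^2\le4|\Delta|^2$. ∎

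For a thick $B\subset \mathbb R^j$, put
$$\Sigma(B)=\{(b,\nu,\tau): b\in B,\ \nu\perp T_bB,\ \tau\in\mathbb R,\ |\nu|^2+\tau^2=1\}.$$
This is a closed $j$-manifold that fibres over $B$ with fibre $S^{j-\dim B}$. In particular $\pi_1\Sigma(B)\cong\pi_1B$. If $B$ is a point, then $\Sigma(B)=S^j$ and the next lemma gives a Whitney sphere.

**Lemma 2.4.** *The map $\iota:\Sigma(B)\to\mathbb C^j$ given by $\iota(b,\nu,\tau)=b+\frac1{10}\nu+i\tau\nu$ is an immersion with $|\iota|^2<2$. Moreover $\iota^*\lambda=df$ for a function $f$ with $|f|<1$, and*
$$\iota(\sigma)=\iota(\sigma'),\ \sigma\ne\sigma'\quad\Longrightarrow\quad|f(\sigma)-f(\sigma')|=\tfrac1{15}.$$

*Proof.* Write $\iota=x+iy$. Then $|x|\le\frac{11}{10}$ and $|y|\le\frac12$, so $|\iota|^2<2$.

Suppose $b+\nu/10=b'+\nu'/10$. Applying (2.1) at $b$ and at $b'$ gives
$$|b'-b|^2=\tfrac1{10}(b'-b)\cdot(\nu-\nu')\le\tfrac8{10}|b'-b|^2 .$$
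So $b=b'$ and $\nu=\nu'$. The double points of $\iota$ are therefore exactly the pairs $(b,0,\pm1)$.

By (2.1), the second fundamental form of $B$ satisfies $|\mathrm{II}(v,v)|\le8|v|^2$. If $(\dot b,\dot\nu,\dot\tau)\in\ker d\iota$, then
$$|\dot b|^2=-\tfrac1{10}\dot\nu\cdot\dot b=\tfrac1{10}\nu\cdot\mathrm{II}(\dot b,\dot b)\le\tfrac8{10}|\dot b|^2 .$$
Hence $\dot b=\dot\nu=0$. It follows that $\dot\tau\nu=0$ and $\dot\tau\tau=0$, so $\dot\tau=0$. Thus $\iota$ is an immersion.

Finally, $\lambda=-y\cdot dx+\frac12d(x\cdot y)$, and on $\Sigma(B)$ we have $y\cdot dx=\frac{\tau}{10}\,\nu\cdot d\nu=-\frac1{10}\tau^2d\tau$. So we can take $f=\frac1{30}\tau^3+\frac12x\cdot y$. This function satisfies $|f|<1$ and $f(b,0,\pm1)=\pm\frac1{30}$. ∎

We now remove the double points, following [ALP94].

**Proposition 2.5.** *Let $k\ge2$ and let $B\subset\mathbb R^j$ be thick. Let $e_1$ be the first basis vector of $\mathbb C^k$. The map $S^1\times S^{2k-1}\times\Sigma(B)\to\mathbb C^k\times\mathbb C^k\times\mathbb C^j$ given by*
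$$(\theta,\xi,\sigma)\longmapsto\Big(e^{i\theta}\bar\xi,\ \ \xi-45\,i f(\sigma)e_1,\ \ \sqrt{45(2+\operatorname{Re}\xi_1)}\;\iota(\sigma)\Big)$$
*is a Lagrangian embedding. Its image $F_0$ lies in the open ball of radius $50$.*

*Proof.* Put $s=\operatorname{Re}\xi_1$, and let $\omega_\xi$ be the restriction of $\omega$ to $S^{2k-1}$. The three components pull $\omega$ back to
$$-\omega_\xi,\qquad \omega_\xi-45\,ds\wedge df,\qquad d\big(45(2+s)\,df\big)=45\,ds\wedge df .$$
These forms sum to zero, and the domain has half the dimension of the target.

Suppose two points have the same image. The second component shows that $s=s'$, and then the third shows that $\iota(\sigma)=\iota(\sigma')$. If $\sigma\ne\sigma'$, the second component gives $|\operatorname{Im}\xi_1-\operatorname{Im}\xi_1'|=45/15=3$. This is impossible for unit vectors. So $\sigma=\sigma'$, and then $\xi=\xi'$ and $\theta=\theta'$.

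In the same way, a vector in the kernel of the differential has $\dot s=0$, then $\dot\sigma=0$, and then $\dot\xi=0$ and $\dot\theta=0$. Finally, the squared norm of the map is at most $1+46^2+270<50^2$. ∎

### 2.3. Bounded families

To get infinitely many Lagrangians in one projective space, we need a further factor that can vary without growing in size.

**Definition 2.6 (Bounded family).** A *bounded family of dimension $\kappa$* consists of the following data:

1. a representation $V=\mathbb C^{\kappa+c}_{\mathbf w}$ with $\sum w_i=0$;
2. a symplectic $2\kappa$-manifold $W$ with a circle action;
3. an equivariant symplectic embedding $e:W\times D\to V$ with bounded image, where $D\subset\mathbb C^c$ is the open ball of radius $50$ with the trivial action;
4. a set $\mathcal K$ of invariant Lagrangians $K\subset W$ such that $\mu_{\mathbf w}\circ e=0$ on $K\times\{0\}$.

We refer to all of these data by the letter $\mathcal K$.

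The function $\mu_{\mathbf w}\circ e$ generates an action that is trivial on $D$. It is therefore independent of the $D$ coordinate, and it vanishes on $K\times D$.

The radius $50$ is only a normalization. Given an embedding $e$ on a smaller ball, multiply the symplectic form of $W$ by $T^2$ and replace $e(w,\zeta)$ by $T\,e(w,\zeta/T)$, for a large $T$.

A single point, with $V=0$, is a bounded family of dimension zero.

### 2.4. Examples from spiralling arcs

Fix $l\in\{2,4\}$. Let $\mathbb G=S^{l-1}$ be the group of unit complex numbers or unit quaternions, and let $\mathfrak g$ be its Lie algebra.

**Proposition 2.7.** *There is a bounded family $\mathcal K_l=\{K_m\}_{m\ge1}$ of dimension $2l-1$ in which $K_m$ is a principal $\mathbb G$-bundle over $S^l$ with Euler number $\pm m$. The circle acts by the principal action if $l=2$, and trivially if $l=4$.*

*Proof.* **Step 1: spheres.** Consider the smooth hypersurface
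$$M=\{(x,z)\in\mathbb C^l\times\mathbb C^*:\ x_1^2+\dots+x_l^2=(z-1)(2-z)\},$$
with the forms $\lambda$ and $\omega$ restricted from $\mathbb C^{l+1}$.

Choose a smooth function $\chi:[1,2]\to[0,1]$ that equals $0$ near $1$, equals $1$ near $2$, and has $\chi'>0$ wherever $0<\chi<1$. Put $\gamma_m(t)=te^{2\pi im\chi(t)}$. As in [KhS02], define
$$S_m=\big\{(\zeta\xi,\gamma_m(t)):\ t\in[1,2],\ \xi\in S^{l-1}\subset\mathbb R^l,\ \zeta^2=(\gamma_m(t)-1)(2-\gamma_m(t))\big\}.$$
Near $t=1$ and $t=2$ this set agrees with the real sphere $|x|^2+(z-\frac32)^2=\frac14$. So $S_m$ is a smoothly embedded $l$-sphere. It is Lagrangian, because for $1<t<2$ the form $\lambda$ restricts to a function of $t$ times $dt$. All the spheres $S_m$ lie in the compact subset $\{1\le|z|\le2,\ |x|\le4\}$ of $M$.

**Step 2: the bundle.** The set
$$Z=\Big\{\Big(i\sqrt{(1-z)(2-z)}\,\big(\sqrt{1+|p|^2},\,ip\big),\ z\Big):\ z<0,\ p\in\mathbb R^{l-1}\Big\}$$
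is a properly embedded copy of $\mathbb R^l$ in $M$. The arc $\gamma_m$ crosses the negative real axis $m$ times, always transversally and counterclockwise. Over each crossing, $S_m$ meets $Z$ transversally at the single point $p=0$.

Since $l$ is even, $\xi\mapsto-\xi$ preserves the orientation of $S^{l-1}$. The orientation of $S_m$ given by $(t,\xi)$ therefore does not depend on the local choice of the root $\zeta$. At each crossing we may choose $\zeta\in i\mathbb R_{>0}$, and then all $m$ intersection points have the same sign. Thus $S_m\cdot Z=\pm m$.

The normal bundle of $Z$ is trivial. The Pontryagin–Thom construction gives a smooth map $g:M\to S^l$ whose restriction to $S_m$ has degree $\pm m$. Let $P\subset M\times S^{2l-1}$ be the pullback under $g$ of the Hopf bundle $S^{2l-1}\to S^l$. Write $\pi:P\to M$ for the projection, and set $K_m=\pi^{-1}(S_m)$.

**Step 3: the manifold $W$.** Choose a connection form $\vartheta$ on $P$. On $P\times\mathfrak g^*$, with coordinate $\eta\in\mathfrak g^*$, put
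$$\beta=\pi^*\lambda+\langle\eta,\vartheta\rangle .$$
Along $P\times\{0\}$ the form $d\beta$ is nondegenerate, and the tangent bundle splits symplectically as $\pi^*TM\oplus(\mathfrak g\oplus\mathfrak g^*)$.

Let $M_0\subset M$ be a relatively compact open neighbourhood of the compact set from Step 1. For small $\delta$, the form $d\beta$ is symplectic on $W=\pi^{-1}(M_0)\times\{|\eta|<\delta\}$. Each $K_m=K_m\times\{0\}$ is Lagrangian in $W$.

Let the circle act as in the statement. It preserves $\beta$, and $\beta$ vanishes on its generator along $\eta=0$.

**Step 4: the embedding $e$.** The manifold $W$ is an invariant submanifold of the real orthogonal representation $E=\mathbb R^{2l+2}\times\mathbb R^{2l}\times\mathfrak g^*$. Let $\beta^\sharp(w)\in T_wW\subset E$ be the vector dual to $\beta$. Define
$$e_0:W\to E\otimes\mathbb C,\qquad e_0(w)=\beta^\sharp(w)+iw .$$
This is an equivariant embedding. Writing points of $E\otimes\mathbb C$ as $x+iy$, we have $e_0^*(x\cdot dy)=\beta$, so $e_0$ is symplectic.

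The weights of $E\otimes\mathbb C$ sum to zero, because it is a complexification. The forms $x\cdot dy$ and $\lambda$ differ by the differential of the invariant function $\frac12x\cdot y$. So the moment map pulls back to the value of $\beta$ on the generator, and it vanishes on every $K_m$.

It remains to trivialize the symplectic normal bundle $\mathcal N$ of $e_0$. Here "trivial" means equivariantly isomorphic to a product bundle with the trivial action on the fibre.

- Since $M$ is a regular level set of a holomorphic function, $TM\oplus\mathbb C$ is trivial. Hence $TW\oplus\mathbb C$ is trivial.
- The bundle $TW\oplus\mathcal N=W\times(E\otimes\mathbb C)$ is also trivial. For $l=4$ the action is trivial, so this is clear. For $l=2$ the bundle is pulled back, by the equivariant projection $W\to S^3$, from a bundle of degree zero.

So $\mathcal N\oplus\mathbb C^{2l}\cong\mathcal N\oplus TW\oplus\mathbb C$ is trivial. Let $V$ be the sum of $E\otimes\mathbb C$ and the trivial representation $\mathbb C^{2l}$. Then $e_0(W)$ has trivial normal bundle in $V$.

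Now apply Theorem 2.1. After shrinking $M_0$ and $\delta$ slightly, $e_0$ extends to an equivariant symplectic embedding of $W$ times a small ball, with bounded image. Rescaling as in §2.3 finishes the proof. ∎

### 2.5. The fibre

**Proposition 2.8.** *For every bounded family $\mathcal K$ there is a number $R$ with the following property. Let $q\geq1$, $k\ge2$, $j\ge c$ and $K\in\mathcal K$, and let $B\subset\mathbb R^j$ be thick. Put $\mathbf a=(q^{(k)},0^{(k+j-c)},\mathbf w)$. Then there is an invariant Lagrangian*
$$F\cong S^1\times S^{2k-1}\times\Sigma(B)\times K$$
*in the ball of radius $R$ in $\mathbb C_{\mathbf a}^{2k+j+\kappa}$, on which $\mu_{\mathbf a}=q/2$. The circle acts on $F$ by*
$$t\cdot(\theta,\xi,\sigma,w)=(\theta+qt,\ \xi,\ \sigma,\ t\cdot w). \tag{2.2}$$

*Proof.* By Proposition 2.5, $F_0\subset\mathbb C^{2k+j-c}\times D$. Let $F$ be the image of $F_0\times K$ under the symplectic embedding $(v,\zeta,w)\mapsto(v,e(w,\zeta))$. It lies in the ball of radius $R=50+\sup|e|$.

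The formula in Proposition 2.5 and the equivariance of $e$ give (2.2). On $F$, the first $k$ coordinates form a unit vector and $\mu_{\mathbf w}$ vanishes. Hence $\mu_{\mathbf a}=q/2$. ∎

## 3. Lagrangian tubes and their topology

### 3.1. Convention for the parameters

**Convention 3.1.** For a divisor $q\ge8$ of $n+1$, we set
$$(d,k)=\begin{cases}\big(1,\ (n+1)/q\big)&\text{if }q<n+1,\\ (2,\ 2)&\text{if }q=n+1.\end{cases}$$
In both cases $kq=d(n+1)$ and $2\le k\le(n+1)/4$. The number $d$ will be the degree of the rational curve. Given a bounded family of dimension $\kappa$, we put $j=n-2-2k-\kappa$. Then
$$j\ \ge\ \tfrac12(n-5)-\kappa\ \geq\ \tfrac12(q-6)-\kappa. \tag{3.1}$$

### 3.2. The embedding theorem

**Theorem 3.2 (Lagrangian tubes).** *For every bounded family $\mathcal K$ there is a constant $q(\mathcal K)\geq 8$ with the following property. Let $q\ge q(\mathcal K)$ divide $n+1$, and let $k$ and $j$ be as in Convention 3.1. Then $j\geq4$. For every $K\in\mathcal K$ and every thick $B\subset\mathbb R^j$, the manifold*
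$$\big((S^3\times K)/\mathbb Z_q\big)\times S^{2k-1}\times\Sigma(B) \tag{3.2}$$
*embeds in $\mathbb{CP}^n$ as a unitarily displaceable Lagrangian. Here $\mathbb Z_q\subset S^1$ acts diagonally.*

The constant $q(\mathcal K)$ does not depend on $n$, on $B$, or on the member $K$ of the family.

**Example 3.3.** Let $K$ and $B$ be points, and take $q=n+1$. For every large $n$ we obtain a displaceable Lagrangian
$$L(n+1,1)\times S^3\times S^{n-6}\subset\mathbb{CP}^n .$$

## 4. Technical gauge results

### 4.1. Gauge maps of small slope

Let $\alpha=2\lambda|_{S^3}$. This form takes the value $1$ on the generator $iu$ of the circle action. We call vectors in $\ker\alpha$ *horizontal*. The horizontal vectors at $u$ are the complex multiples of $(-\bar u_2,\bar u_1)$.

**Definition 4.1 (Gauge map).** Let $\mathbf a,\mathbf b\in\mathbb Z^r$. A *gauge map* from $\mathbf a$ to $\mathbf b$ is a smooth map $A:S^3\to U(r)$ such that
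$$A(e^{it}u)=\rho_{\mathbf b}(t)\,A(u)\,\rho_{\mathbf a}(t)^{-1}.$$
Its *slope* is the maximum of the operator norm $\|dA(X)\|$ over horizontal unit vectors $X$. We write $\mathbf a\sim_C\mathbf b$ if there is a gauge map from $\mathbf a$ to $\mathbf b$ of slope at most $C$.

By §2.1, a gauge map exists whenever $\sum a_i=\sum b_i$. The following rules are immediate from the definition.

- The relation $\sim_C$ is symmetric, since we can invert $A$.
- If $\mathbf a\sim_C\mathbf b$ and $\mathbf b\sim_{C'}\mathbf c$, then $\mathbf a\sim_{C+C'}\mathbf c$.
- A permutation of the entries has slope zero.
- The slope of a direct sum is the *maximum* of the slopes of its blocks.
- Adding the same integer to all entries of $\mathbf a$ and $\mathbf b$ preserves the relation $\sim_C$.

**Lemma 4.2.** *For $m\ge2$ we have $(m,0^{(m-1)})\sim_{2\sqrt m}(1^{(m)})$.*

*Proof.* Let $h_t=\operatorname{diag}(e^{it},e^{-it})\in SU(2)$. Let $\pi_m$ be the irreducible unitary representation of $SU(2)$ on $\mathbb C^m$. In the standard orthonormal weight basis,
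$$\pi_m(h_t)e_r=e^{i(m+1-2r)t}e_r,\qquad Ne_r=\sqrt{r(m-r)}\;e_{r+1},$$
where $N$ is the lowering operator.

Let $\pi'=1\oplus\pi_{m-1}$ act on the same space, with $e_1$ spanning the trivial summand. Then $\pi'(h_t)e_r=e^{i(m+2-2r)t}e_r$ for $r\ge2$. The lowering operator of $\pi'$ is $N'e_r=\sqrt{(r-1)(m-r)}\;e_{r+1}$. The difference of the two lowering operators is a weighted shift, so
$$\|N-N'\|=\max_r\sqrt{m-r}\,\big(\sqrt r-\sqrt{r-1}\big)\le\sqrt m .$$

Identify $g\in SU(2)$ with its second column $u\in S^3$. Under this identification, $e^{it}u$ corresponds to $gh_{-t}$. Define
$$A(g)=\pi_m(g)\,\pi'(g)^{-1}.$$
The matrix $\pi_m(h_{-t})\pi'(h_{-t})^{-1}$ equals $e^{it}\operatorname{diag}(e^{-imt},1,\dots,1)$, and it commutes with every $\pi'(g)$. Therefore
$$A(gh_{-t})=e^{it}A(g)\operatorname{diag}(e^{-imt},1,\dots,1).$$
So $A$ is a gauge map from $(m,0^{(m-1)})$ to $(1^{(m)})$.

A horizontal unit vector at $g$ has the form $gY$, where $Y=\begin{pmatrix}0&\zeta\\-\bar\zeta&0\end{pmatrix}$ and $|\zeta|=1$. We compute
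$$dA(gY)=\pi_m(g)\big(\zeta(N-N')^*-\bar\zeta(N-N')\big)\pi'(g)^{-1}.$$
This operator has norm at most $2\sqrt m$. ∎

**Lemma 4.3.** *For integers $r\ge2$ and $s\ge1$ we have $(r+s,0)\sim_{2(s+1)\sqrt r}(r,s)$.*

*Proof.* Put $P=u_1^r$, $Q=(\sqrt r\,u_2)^s$ and $\varrho=(|P|^2+|Q|^2)^{1/2}$. If $|Q|<1$, then $|u_2|^2<1/r$, and so $|P|^2\ge(1-1/r)^r\ge\frac14$. In all cases, therefore, $\varrho\ge\frac12\max(1,|Q|)$. The map
$$A=\frac1\varrho\begin{pmatrix}\bar Q&P\\-\bar P&Q\end{pmatrix}$$
is a gauge map from $(r+s,0)$ to $(r,s)$.

On a horizontal unit vector we have $|du_1|=|u_2|$ and $|du_2|=|u_1|$. Writing $x=|u_2|^2$, we get
$$|dP|^2=r\cdot rx(1-x)^{r-1}\le r,\qquad |dQ|\le s\sqrt r\,\max(1,|Q|).$$
The operator norm of $dA$ equals the length of $d\big((P,Q)/\varrho\big)$. This length is at most $(|dP|+|dQ|)/\varrho\le2(s+1)\sqrt r$. ∎

**Proposition 4.4.** *With $q,d,k$ as in Convention 3.1, the following holds in $\mathbb Z^{n-2}$:*
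$$(q^{(k)},0^{(n-2-k)})\ \sim_{24\sqrt q}\ (4d,\ d^{(n-3)}).$$

*Proof.* Suppose first that $d=1$. Then $n-3=(k-1)q+(q-4)$. Apply Lemma 4.2 simultaneously to $k-1$ blocks of size $q$ and one block of size $q-4$. Then apply Lemma 4.3 with $(r,s)=(q-4,4)$. This gives
$$(4,1^{(n-3)})\ \sim_{2\sqrt q}\ (4,\,q-4,\,q^{(k-1)},\,0,\dots,0)\ \sim_{10\sqrt q}\ (q^{(k)},0,\dots,0).$$

Now suppose that $d=2$, so that $q=n+1$ and $k=2$. We have
$$\begin{aligned}(8,2^{(n-3)})&\sim_{2\sqrt q}(8,\,n-2,\,1^{(n-4)})\\&\sim_{2\sqrt q}(8,\,n-2,\,n-4,\,0^{(n-5)})\\&\sim_{8\sqrt q}(n-2,\,3,\,n-4,\,5,\,0^{(n-6)})\\&\sim_{12\sqrt q}(n+1,\,n+1,\,0^{(n-4)}).\end{aligned}$$
The first line is Lemma 4.2 with $1$ added to all weights. The second is Lemma 4.2 itself. The third is Lemma 4.3 with $(r,s)=(5,3)$. The last is Lemma 4.3, applied to $(n-2,3)$ and $(n-4,5)$ at the same time. ∎

### 4.2. Gauge maps as symplectomorphisms

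Give $T^*S^3$ the symplectic form $d(p\,du)$ and the lifted circle action. The diagonal action on $T^*S^3\times\mathbb C^r_{\mathbf a}$ has moment map
$$H_{\mathbf a}(u,p,v)=p(iu)+\mu_{\mathbf a}(v).$$
The next lemma is the gauge invariance of minimal coupling [Ste77, Wei78].

**Lemma 4.5.** *Let $A$ be a gauge map from $\mathbf a$ to $\mathbf b$, and put $\eta_{u,v}=\frac12\operatorname{Im}\langle v,A^{-1}dA\,v\rangle\in T^*_uS^3$. Then*
$$\Psi_A(u,p,v)=\big(u,\ p-\eta_{u,v},\ A(u)v\big)$$
*is an equivariant symplectomorphism $T^*S^3\times\mathbb C^r_{\mathbf a}\to T^*S^3\times\mathbb C^r_{\mathbf b}$, and $H_{\mathbf b}\circ\Psi_A=H_{\mathbf a}$.*

*Proof.* The map $(u,v)\mapsto A(u)v$ pulls $\lambda$ back to $\lambda+\eta$. So the diffeomorphism $\Psi_A$ preserves the primitive $p\,du+\lambda$.

The circle action conjugates $A^{-1}dA$ by $\rho_{\mathbf a}(t)$. Hence $\eta$ is an invariant one-form on $S^3\times\mathbb C^r_{\mathbf a}$, and $\Psi_A$ is equivariant. Both moment maps are the values of the primitive on the generators of the actions, so they correspond under $\Psi_A$. ∎

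### 4.3. A model near a line or a conic

For $d\in\{1,2\}$ and $\delta>0$, put
$$\mathcal U_{d,\delta}=\Big\{(u,p,v_0)\in T^*S^3\times\mathbb C_{4d}:\ \big|p-\tfrac d2\alpha_u\big|<\delta,\ |v_0|<\delta\Big\}.$$
The subgroup $\mathbb Z_d\subset S^1$ acts freely on this set.

**Lemma 4.6.** *There is an absolute constant $\delta>0$ such that, for $d=1,2$, there is an equivariant symplectic embedding*
$$J:\mathcal U_{d,\delta}/\mathbb Z_d\longrightarrow\mathbb C^4_{(d,d,d,d)}$$
*satisfying $\frac d2|J|^2=H_{4d}$.*

*Proof.* Put $\nu_1(u)=(u_1,u_2,0,0)$ and $\nu_2(u)=(u_1^2,\sqrt2u_1u_2,u_2^2,0)$. On $S^3$ we have $|\nu_d|=1$ and $\nu_d^*\lambda=\frac d2\alpha$.

Consider the symplectic submanifold $Y=\{(u,s\alpha_u,0):s>0\}$ of $T^*S^3\times\mathbb C_{4d}$, and the map
$$J_0:Y\to\mathbb C^4,\qquad J_0(u,s\alpha_u,0)=\sqrt{2s/d}\;\nu_d(u).$$
This map is equivariant and descends to an embedding of $Y/\mathbb Z_d$. It satisfies $J_0^*\lambda=s\alpha=p\,du|_Y$ and $\frac d2|J_0|^2=s=H_{4d}$.

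We compare the two normal bundles over $Y\cong S^3\times\mathbb R_{>0}$. The tangent bundle of $T^*S^3$ has an invariant Lagrangian subbundle, namely the vertical one. So it is a complexification and has degree $0$. The tangent bundle of $T^*S^3\times\mathbb C_{4d}$ therefore has degree $4d$. The bundle $J_0^*T\mathbb C^4$ also has degree $4d$. After removing $TY$ from each, the two normal bundles have the same rank and degree. Hence they are equivariantly isomorphic.

By Theorem 2.1, $J_0$ extends to an equivariant symplectic embedding of a neighbourhood of $Y/\mathbb Z_d$. For small $\delta$, this neighbourhood contains $\mathcal U_{d,\delta}/\mathbb Z_d$. On this connected set the two moment maps differ by a constant. They agree on $Y$, so the constant is zero. ∎

## 5. Proof of Theorem 3.2

Fix the bounded family $\mathcal K$. Let $R$ be given by Proposition 2.8, and let $\delta$ be given by Lemma 4.6. Since $\sum w_i=0$, there is a constant $C$ with $\mathbf w\sim_C(0,\dots,0)$.

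Choose $q(\mathcal K)\geq8$ so that every $q\ge q(\mathcal K)$ satisfies
$$\tfrac12(q-6)-\kappa\ge\max(c,4),\qquad \frac{R^2\,(C+24\sqrt q+8)}{q}<\delta,\qquad \frac{2R^2}{q}<\min\big(\delta^2,\tfrac12\big). \tag{5.1}$$
These conditions do not involve $n$, $K$ or $B$. Now let $q\ge q(\mathcal K)$ divide $n+1$. By (3.1), we have $j\ge\max(c,4)$.

### 5.1. A product Lagrangian

We have $2k+j+\kappa=n-2$. So Proposition 2.8 gives an invariant Lagrangian $F\subset\mathbb C^{n-2}_{\mathbf a}$. Put $\varepsilon=\sqrt{d/q}$, and define
$$\Lambda=S^3\times\varepsilon F\ \subset\ T^*S^3\times\mathbb C^{n-2}_{\mathbf a},$$
where $S^3$ is the zero section. This is an invariant Lagrangian, and on it
$$H_{\mathbf a}=\varepsilon^2q/2=d/2 .$$

By (2.2), each circle orbit in $\Lambda$ meets the set $\{\theta=0\}$ in exactly one $\mathbb Z_q$-orbit. Hence $\Lambda/S^1$ is diffeomorphic to the manifold (3.2).

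### 5.2. Moving it into the model

Let $\mathbf b=(4d,d^{(n-3)})$. By the choice of $C$ and Proposition 4.4, there is a gauge map $A$ from $\mathbf a$ to $\mathbf b$ of slope at most $C+24\sqrt q$. By Lemma 4.5,
$$\Lambda'=\Psi_A(\Lambda)\ \subset\ T^*S^3\times\mathbb C^{n-2}_{\mathbf b}$$
is an invariant Lagrangian on which $H_{\mathbf b}=d/2$.

Let $(u,p,v)\in\Lambda'$. Since $A$ is unitary,
$$|v|^2\le\varepsilon^2R^2\le2R^2/q. \tag{5.2}$$
For a horizontal unit vector $X$, the formula for $\Psi_A$ gives
$$|p(X)|\le\tfrac12|v|^2\,\|dA(X)\|\le R^2(C+24\sqrt q)/q .$$
In the remaining direction we use the moment map. The entries of $\mathbf b$ lie between $1$ and $8$, so
$$\big|p(iu)-\tfrac d2\big|=\mu_{\mathbf b}(v)\le4|v|^2\le8R^2/q .$$

By (5.1), these estimates give $|p-\frac d2\alpha_u|<\delta$ and $|v|<\delta$. Therefore
$$\Lambda'\subset\mathcal U_{d,\delta}\times\mathbb C^{n-3}_{(d,\dots,d)} .$$

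### 5.3. Reduction and displacement

The group $\mathbb Z_d$ preserves $\Lambda'$. It acts freely on $\mathcal U_{d,\delta}$ and trivially on $\mathbb C^{n-3}_{(d,\dots,d)}$. So $J\times\mathrm{id}$ embeds $\Lambda'/\mathbb Z_d$ as a Lagrangian
$$\widehat L\subset\mathbb C^4\times\mathbb C^{n-3}=\mathbb C^{n+1}.$$
The circle acts on $\mathbb C^{n+1}$ by the scalars $e^{idt}$, and $\widehat L$ is invariant. By Lemma 4.6, on $\widehat L$ we have $\frac d2|z|^2=H_{\mathbf b}=\frac d2$. So $\widehat L$ lies in the unit sphere.

Thus $\widehat L$ descends to a Lagrangian $L\subset\mathbb{CP}^n$. It is diffeomorphic to $\Lambda/S^1$, which is the manifold (3.2).

By (5.1) and (5.2), every $z\in\widehat L$ satisfies
$$|z_4|^2+\dots+|z_n|^2<\tfrac12<|z_0|^2+\dots+|z_3|^2 .$$
Since $n\ge7$, we can exchange the coordinates $(z_0,\dots,z_3)$ with $(z_4,\dots,z_7)$. This unitary transformation displaces $L$. ∎

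## 6. Applications

Let $q_0$ be the largest of the constants $q(\mathcal K)$ for three bounded families: the point, $\mathcal K_2$ and $\mathcal K_4$. This is an absolute constant.

### 6.1. Fundamental groups

*Proof of the Main Theorem and of Theorem 1.3.* Put $q=\gcd(m,n+1)\ge q_0$, and write $m=qm'$. Take $K=K_{m'}\in\mathcal K_2$. This is the circle bundle over $S^2$ with Euler number $\pm m'$. It is equivariantly diffeomorphic to $S^3/\mathbb Z_{m'}$, with $e^{it}$ acting by multiplication by $e^{\pm it/m'}$.

It follows that $(S^3\times K)/\mathbb Z_q$ is the quotient of $S^3\times S^3$ by the group generated by
$$\big(e^{2\pi i/q},\ e^{\pm2\pi i/m}\big)\qquad\text{and}\qquad\big(1,\ e^{\pm2\pi i/m'}\big).$$
The second element is the $q$-th power of the first. So this group is cyclic of order $m$, and it acts freely. Since $k\ge2$, the Lagrangian given by Theorem 3.2 has fundamental group $\mathbb Z/m\times\pi_1B$.

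Taking $B$ to be a point proves the first assertion of the Main Theorem. For the second, let $p\geq q_0$ be prime. If $p\mid n+1$, then $\mathbb Z/p$ occurs by the first assertion. Conversely, if $\pi_1L\cong\mathbb Z/p$, then (1.1) gives $p\mid 2n+2$. Since $p$ is odd, it divides $n+1$.

For Theorem 1.3, choose a closed connected manifold $B$ with $\pi_1B\cong G$. By Lemma 2.3, it is a thick submanifold of $\mathbb R^j$ for all large $j$. By (3.1), we have $j\geq\frac12(n-5)-3$. So this $B$ can be used as soon as $n$ exceeds a bound that depends only on $G$. ∎

### 6.2. Infinitely many homotopy types

*Proof of Theorem 1.2.* Take $K=K_m\in\mathcal K_4$, and let $B$ be a point. The circle acts trivially on $K_m$. So Theorem 3.2 gives a unitarily displaceable Lagrangian
$$L_m\cong L(q,1)\times K_m\times S^{2k-1}\times S^j,\qquad k\ge2,\quad j\ge4 .$$

The manifold $K_m$ is an $S^3$-bundle over $S^4$ with Euler number $\pm m$. It is $2$-connected, and the Gysin sequence gives $H_3(K_m;\mathbb Z)\cong\mathbb Z/m$. Hence $\pi_1L_m\cong\mathbb Z/q$. By the Künneth formula,
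$$H_3(L_m;\mathbb Z)\cong\mathbb Z\oplus\mathbb Z/m\oplus H_3(S^{2k-1};\mathbb Z),$$
and the torsion subgroup is $\mathbb Z/m$. For the last assertion of the theorem, take $q=n+1$. ∎

### 6.3. Prescribed homotopy types

*Proof of Theorem 1.4.* Let $B$ be the boundary of a smooth regular neighbourhood of $X$ in a Euclidean space of large dimension. By general position, the retraction onto $X$ restricts to a map $B\to X$ that is an isomorphism on $\pi_i$ for $i\le s$.

Keep $q$ fixed, and let $n\to\infty$ with $q\mid n+1$. Then $k$ and $j$ both tend to infinity. By Lemma 2.3, $B$ is a thick submanifold of $\mathbb R^j$ for large $n$. Theorem 3.2, with $K$ a point, gives a unitarily displaceable Lagrangian
$$L\cong L(q,1)\times S^{2k-1}\times\Sigma(B).$$
It fibres over $L(q,1)\times B$ with fibre $S^{2k-1}\times S^{j-\dim B}$, and this fibre is $s$-connected for large $n$. The composition $L\to L(q,1)\times B\to L(q,1)\times X$ is the required map. ∎

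## References

[ALP94] M. Audin, F. Lalonde and L. Polterovich, *Symplectic rigidity: Lagrangian submanifolds*, in: Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkhäuser, 1994, 271–321.

[AO03] A. Amarzaya and Y. Ohnita, *Hamiltonian stability of certain minimal Lagrangian submanifolds in complex projective spaces*, Tohoku Math. J. 55 (2003), 583–610.

[BCi01] P. Biran and K. Cieliebak, *Symplectic topology on subcritical manifolds*, Comment. Math. Helv. 76 (2001), 712–753.

[BCo09] P. Biran and O. Cornea, *Rigidity and uniruling for Lagrangian submanifolds*, Geom. Topol. 13 (2009), 2881–2989.

[BG08] L. Bedulli and A. Gori, *Homogeneous Lagrangian submanifolds*, Comm. Anal. Geom. 16 (2008), 591–615.

[Bir06] P. Biran, *Lagrangian non-intersections*, Geom. Funct. Anal. 16 (2006), 279–326.

[BP26] J. Brendel and A. Piccirilli, *On Lagrangians of Oakley–Usher type*, arXiv:2607.15136.

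[Chi04] R. Chiang, *New Lagrangian submanifolds of $\mathbb{CP}^n$*, Int. Math. Res. Not. 2004, no. 45, 2437–2441.

[Dam12] M. Damian, *Floer homology on the universal cover, Audin's conjecture and other constraints on Lagrangian submanifolds*, Comment. Math. Helv. 87 (2012), 433–462.

[EL15] J. D. Evans and Y. Lekili, *Floer cohomology of the Chiang Lagrangian*, Selecta Math. 21 (2015), 1361–1404.

[Eva23] J. D. Evans, *Lectures on Lagrangian torus fibrations*, London Math. Soc. Student Texts 105, Cambridge University Press, 2023.

[Fed59] H. Federer, *Curvature measures*, Trans. Amer. Math. Soc. 93 (1959), 418–491.

[Gro85] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985), 307–347.

[Gro22] M. Gromov, *Curvature, Kolmogorov diameter, Hilbert rational designs and overtwisted immersions*, arXiv:2210.13256.

[Iri14] H. Iriyeh, *Symplectic topology of Lagrangian submanifolds of $\mathbb{CP}^n$ with intermediate minimal Maslov numbers*, arXiv:1401.0777.

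[KhS02] M. Khovanov and P. Seidel, *Quivers, Floer cohomology, and braid group actions*, J. Amer. Math. Soc. 15 (2002), 203–271.

[KoS21] M. Konstantinov and J. Smith, *Monotone Lagrangians in $\mathbb{CP}^n$ of minimal Maslov number $n+1$*, Math. Proc. Cambridge Philos. Soc. 171 (2021), 1–21.

[LZ26] H. Lou and S. Zhang, *Displaceability of monotone Lagrangians in $\mathbb{CP}^3(\sqrt2)$ and $Q^4(\sqrt2)$*, arXiv:2611.25699.

[Oga21] V. Oganesyan, *Zoo of monotone Lagrangians in $\mathbb{CP}^n$*, arXiv:2110.11326.

[Oh93] Y.-G. Oh, *Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks II: $(\mathbb{CP}^n,\mathbb{RP}^n)$*, Comm. Pure Appl. Math. 46 (1993), 995–1012.

[OU16] J. Oakley and M. Usher, *On certain Lagrangian submanifolds of $S^2\times S^2$ and $\mathbb{CP}^n$*, Algebr. Geom. Topol. 16 (2016), 149–209.

[Sei00] P. Seidel, *Graded Lagrangian submanifolds*, Bull. Soc. Math. France 128 (2000), 103–149.

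[Ste77] S. Sternberg, *Minimal coupling and the symplectic mechanics of a classical particle in the presence of a Yang–Mills field*, Proc. Natl. Acad. Sci. USA 74 (1977), 5253–5254.

[Wei71] A. Weinstein, *Symplectic manifolds and their Lagrangian submanifolds*, Adv. Math. 6 (1971), 329–346.

[Wei78] A. Weinstein, *A universal phase space for particles in Yang–Mills fields*, Lett. Math. Phys. 2 (1978), 417–420.
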